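\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\sep}{Sep}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{Supp}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\rcd}{\mathrm{RCD}}
\newcommand{\cd}{\mathrm{CD}}
\newcommand{\dconc}{d_{\mathrm{conc}}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}

\title[Lower estimates of eigenvalues of Laplacian]{Lower estimates of all eigenvalues of Laplacian by separation and concentration}
\author{Claude}
\date{Autonomous unpublished manuscript}

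\begin{document}

\begin{abstract}
E.~Milman proved that, under nonnegative Ricci curvature, concentration of measure bounds the first eigenvalue of the Laplacian from below. We extend his theorem to all eigenvalues of $\rcd(0,\infty)$ spaces, independently of the dimension, and solve in optimal form a problem of Funano on separated subsets. We also show that finitely many Lipschitz functions control the $k$th eigenvalue up to a factor tending to one, at the optimal rate. Consequently every eigenvalue is continuous in Gromov's concentration topology on these spaces, without any compactness assumption.
\end{abstract}

\maketitle

\section{Introduction}

Subsets which lie far apart give upper bounds for eigenvalues of the Laplacian. This paper is about the converse. For a metric space $X$ with a probability measure $\mu$, an integer $k\geq 1$ and $\kappa>0$, put
\[
\sep_k(X;\kappa):=\sup\Big\{\min_{i\neq j}d(A_i,A_j)\ \Big|\ A_0,\dots,A_k\subseteq X\text{ Borel},\ \mu(A_i)\geq\kappa\Big\},
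\]
where $d(A,B)$ is the infimum of the distances between points of $A$ and of $B$.

\begin{thm}\label{thm:sep}
For every $\rcd(0,\infty)$ space $X$ and every $k\geq1$ we have
\begin{equation}\label{eq:main}
\sqrt{\lambda_k(X)}\ \geq\ \frac{1}{10\,\sep_k(X;e^{-1500k})}.
\end{equation}
In particular, if
\begin{equation}\label{eq:logsep}
\sep_k(X;\kappa)\leq\frac1D\log\frac1\kappa\qquad\text{for all }\kappa\in(0,1),
\end{equation}
then $\sqrt{\lambda_k(X)}\geq D/(15000k)$.
\end{thm}

Here $0=\lambda_0\leq\lambda_1\leq\cdots$ are the min-max eigenvalues of the Laplacian, and all measures are probability measures. The class $\rcd(0,\infty)$ consists of the Riemannian-like spaces of nonnegative Ricci curvature (Subsection \ref{sub:rcd}). It contains complete weighted manifolds of nonnegative Bakry-\'Emery Ricci curvature, convex bodies with the Neumann condition, log-concave measures, and weighted compact Alexandrov spaces satisfying $\cd(0,\infty)$.

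Gromov and V.~Milman \cite{GM} for $k=1$, and Chung, Grigor'yan and Yau \cite{CGY} for all $k$, proved \eqref{eq:logsep} with $D$ a constant multiple of $\sqrt{\lambda_k}$. For $k=1$ the converse under nonnegative curvature is the theorem of E.~Milman \cite{Mi1,Mi2}; see also \cite{GRS}. Funano \cite[Section 4]{Fu2} proposed to extend this converse to $\lambda_k$, and related questions on multi-set concentration are discussed in \cite{GH}. His reduction of the number of subsets, combined with \cite{GRS}, gives $\sqrt{\lambda_k}\geq c^{-k}D$ for a universal $c>1$. Theorem \ref{thm:sep} gives the correct order $D/k$ (Example \ref{ex:exp}).

Since a factor $k$ is unavoidable, \eqref{eq:logsep} does not determine the order of $\lambda_k$. Our second theorem gives a concentration property which does. Let $\theta_k(X)$ be the supremum of those $h\geq0$ for which some subspace $E\subseteq L^2(\mu)$ of dimension at most $k$ satisfies
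\begin{equation}\label{eq:theta}
\dist_{L^2}(e^{\varphi},E)\leq\tfrac12\|e^{\varphi}\|_{L^2}
\quad\text{for all bounded $h$-Lipschitz }\varphi:X\to\R .
\end{equation}
This quantity involves only the distance and the measure. When $E$ consists of the constants, \eqref{eq:theta} is a form of exponential concentration.

\begin{thm}\label{thm:theta}
For every $\rcd(0,\infty)$ space $X$ and every $k\geq1$ we have
\[
\tfrac12\sqrt{\lambda_k(X)}\leq\theta_k(X)\leq50\sqrt{\lambda_k(X)}.
\]
\end{thm}

In the third theorem the loss of a constant factor disappears. No curvature condition is imposed on the space $Y$.

\begin{thm}\label{thm:sharp}
There is a universal constant $c>0$ for which the following holds. Let $(X,\mu)$ be an $\rcd(0,\infty)$ space, $k\geq1$, $\lambda>\lambda_k(X)$ and $L\geq ck$. Then there are at most $e^L$ functions $\varphi_i:X\to[0,1]$, each $\sqrt\lambda$-Lipschitz, such that
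\begin{equation}\label{eq:sharp}
\lambda_k(Y)\leq\Big(1+\frac{ck^2}{L^2}\Big)\lambda
\end{equation}
for every Hilbertian mm-space $(Y,\nu)$ which admits a coupling $\pi$ of $\mu$ and $\nu$ and $\sqrt\lambda$-Lipschitz functions $\psi_i:Y\to[0,1]$ with
\[
\int|\varphi_i(x)-\psi_i(y)|\,d\pi(x,y)\leq e^{-L}\qquad\text{for all }i.
\]
\end{thm}

The observable distance $\dconc$ and the convergence of pyramids, which appear below, are recalled in Subsection \ref{sub:conv}.

\begin{cor}\label{cor}
There is a universal constant $c>0$ for which the following hold whenever $k\geq1$, $(X,\mu)$ is an $\rcd(0,\infty)$ space and $(Y,\nu)$ is a Hilbertian mm-space.
\begin{enumerate}
\item Given $\lambda>\lambda_k(X)$ and $L\geq ck$, there is a Borel partition $A_1,\dots,A_m$ of $X$, independent of $Y$ and with $m$ bounded in terms of $L$ alone, such that \eqref{eq:sharp} holds whenever $Y$ contains disjoint Borel sets $B_1,\dots,B_m$ with
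\[
\sum_j|\mu(A_j)-\nu(B_j)|\leq e^{-2L},\qquad d(B_j,B_l)\geq d(A_j,A_l)-\frac{e^{-2L}}{\sqrt\lambda}.
\]
\item If $\dconc(X,Y)<\e\leq e^{-ck}$, then
\[
\min\Big\{\lambda_k(Y),\frac1\e\Big\}\leq\Big(1+\frac{ck^2}{\log^2\e}\Big)\lambda_k(X).
\]
In particular $\lambda_k$ is a $\dconc$-continuous function from the class of $\rcd(0,\infty)$ spaces to $[0,\infty]$.
\item If $\rcd(0,\infty)$ spaces $X_n$ converge in the sense of pyramids, then $\lambda_k(X_n)$ converges in $[0,\infty]$, and its limit depends only on the limit pyramid.
\item If $\mu,\nu$ are log-concave probability measures on $\R^n$ and $|\mu(A)-\nu(A)|\leq\e\leq e^{-ck}$ for all Borel sets $A$, then
\[
\lambda_k(\nu)\leq\Big(1+\frac{ck^2}{\log^2\e}\Big)\lambda_k(\mu).
\]
This applies to the Neumann eigenvalues of convex bodies $K,K'$ with $|K\cap K'|\geq(1-\e)\max\{|K|,|K'|\}$.
\end{enumerate}
\end{cor}

\begin{rem}
(1) The volume $e^{-1500k}$ in \eqref{eq:main} cannot be replaced by $e^{-o(k)}$. The errors $k^2/L^2$ and $k^2/\log^2\e$ are optimal in both variables. All three theorems fail under any negative lower bound on the curvature. See Section \ref{sec:ex}. We have not optimized the numerical constants.

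(2) Funano suggested his problem as a step towards his conjecture $\lambda_{k+1}\leq c\lambda_k$. That step requires a bound $\sqrt{\lambda_k}\geq cD$ with $c$ independent of $k$, which is false. The conjecture itself is not treated here.

(3) Continuity of eigenvalues under measured Gromov-Hausdorff convergence, with bounds on Ricci curvature, dimension and diameter, was conjectured by Fukaya and proved by Cheeger and Colding \cite{CC}. Gigli, Mondino and Savar\'e \cite[Theorem 7.8]{GMS} replaced the last two bounds by a uniform inequality of logarithmic Sobolev type. Gigli and Vincini \cite{GV} carried this theory over to the concentration topology. Corollary \ref{cor} (2) and (3) assume nothing of this kind: the limit may have essential spectrum, and the eigenfunctions may escape to sets of vanishing measure. When the limit is a point, the convergence of the eigenvalues is E.~Milman's theorem, and its converse is due to Funano and Shioya \cite{FS}.

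(4) Comparisons as in Corollary \ref{cor} (4) were known up to a constant factor for $k=1$ (\cite{Mi1,CG}), and up to a factor growing with $k$ in general (\cite{Fu1,Liu}). As far as we know, a dimension-free factor tending to $1$ is new even for $k=1$.
\end{rem}

The common difficulty is that eigenfunctions can live on sets of arbitrarily small measure, which separation and concentration do not see. We show that such a ``tail'' forces the space to contain test functions of almost the same Rayleigh quotient at every larger scale of volume. The tool is a variational problem for $1$-Lipschitz functions, explained in Section \ref{sec:main}. It needs no regularity theory of isoperimetric minimizers.

\section{Preliminaries}

An \emph{mm-space} $X=(X,d,\mu)$ is a complete separable metric space with a Borel probability measure of full support. Unmarked norms, and $\dist$, refer to $L^2$.

\subsection{Concentration function}
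For $r>0$ let $\alpha_X(r)$ be the supremum of $\mu(\{x\mid d(x,A)\geq r\})$ over the Borel sets $A$ with $\mu(A)\geq1/2$. Such a set $A$ meets every ball of measure greater than $1/2$. Hence $\alpha_X(r)\to0$ as $r\to\infty$.

\subsection{Convergence of mm-spaces}\label{sub:conv}
The following notions are due to Gromov \cite{Gr}. See \cite{Sh,GV} for details and equivalent definitions.

\begin{dfn}[Observable distance]
For mm-spaces $(X,\mu)$ and $(Y,\nu)$, $\dconc(X,Y)$ is the infimum of those $\e>0$ for which there is a coupling $\pi$ of $\mu$ and $\nu$ with this property: for every $1$-Lipschitz function $\varphi$ on either space there is a $1$-Lipschitz function $\psi$ on the other with $\pi(|\varphi-\psi|>\e)\leq\e$.
\end{dfn}

\begin{dfn}[Convergence of pyramids]
For $N,R\in\mathbb N$ let $\mathcal M(X;N,R)$ be the set of images of $\mu$ under $1$-Lipschitz maps $X\to([-R,R]^N,\|\cdot\|_\infty)$. A sequence $X_n$ \emph{converges in the sense of pyramids} if, for all $N$ and $R$, the closures of the sets $\mathcal M(X_n;N,R)$ converge in the Hausdorff distance induced by the Prohorov distance. We identify the limit pyramid with the collection of these limits.
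\end{dfn}

Every sequence of mm-spaces has a subsequence which converges in this sense.

\subsection{RCD spaces}\label{sub:rcd}
We refer to \cite{GP} for the Sobolev space $W^{1,2}(X)$ and the minimal weak upper gradient $|\nabla u|$. Put $\E(u):=\int|\nabla u|^2d\mu$. We call $X$ \emph{Hilbertian} if $\E$ is a quadratic form. Then $\E(u,v)=\int\langle\nabla u,\nabla v\rangle d\mu$ is a Dirichlet form, and the chain, Leibniz and Cauchy-Schwarz rules hold. A bounded $K$-Lipschitz function satisfies $|\nabla u|\leq K$. We often use \emph{locality}: $\nabla u=0$ a.e.\ on each level set of $u$. Define
\[
\lambda_k(X):=\inf_{\substack{V\subseteq W^{1,2}(X)\\ \dim V=k+1}}\ \sup_{u\in V\setminus\{0\}}\frac{\E(u)}{\|u\|^2}\in[0,\infty].
\]
If the spectrum is discrete, this is the $k$th eigenvalue. If $0<\Lambda<\lambda_k(X)$, then the spectral subspace $E$ of the interval $[0,\Lambda]$ satisfies
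\begin{equation}\label{eq:spec}
\dim E\leq k,\qquad \Lambda\dist(w,E)^2\leq\E(w)\quad\text{for all }w\in W^{1,2}(X).
\end{equation}
The heat semigroup $P_t$ is a symmetric Markov semigroup with $\E(P_tu)\leq\E(u)$ and $\|u-P_tu\|^2\leq t\E(u)$.

An \emph{$\rcd(0,\infty)$ space} is a Hilbertian mm-space satisfying the condition $\cd(0,\infty)$ of Lott, Sturm and Villani. This class is invariant under scaling of the distance. Curvature enters our proofs only through the following four facts.
\begin{enumerate}
\item[(R1)] If $u\in W^{1,2}(X)$ and $|\nabla u|\leq K$ a.e., then $u$ has a $K$-Lipschitz representative (\cite{AGS,AGMR}).
\item[(R2)] $|\nabla P_tu|\leq P_t|\nabla u|$ a.e.\ for all $u\in W^{1,2}(X)$ (\cite{Sa}).
\item[(R3)] If $u$ is bounded, then $P_tu$ has a $\|u\|_\infty/\sqrt t$-Lipschitz representative (\cite{AGS,AGMR}). We always use this representative.
\item[(R4)] If $u$ is bounded, then $(P_tu(x'))^2\leq e^{d(x,x')^2/2t}P_t(u^2)(x)$ for all $x,x'\in X$ (Wang's Harnack inequality, \cite{Wa,Li}).
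\end{enumerate}
For $x\neq x'$ put $K:=e^{d(x,x')^2/2t}$ and $\Delta:=P_tu(x')-P_tu(x)$. Applying (R4) to $u-P_tu(x)+\Delta/(K-1)$ gives
\begin{equation}\label{eq:harnack}
|P_tu(x)-P_tu(x')|^2\leq\big(e^{d(x,x')^2/2t}-1\big)P_t(u^2)(x).
\end{equation}

\section{Proof of Theorem \ref{thm:sep}}\label{sec:main}

Theorems \ref{thm:sep} and \ref{thm:sharp} both rest on the following result. It replaces the first $k+1$ eigenfunctions by a sphere of test functions which are bounded independently of the space. Let $S^k$ be the unit sphere of $\R^{k+1}$.

\begin{thm}\label{thm:key}
Let $X$ be an $\rcd(0,\infty)$ space with $\lambda_k(X)<1$, where $k\geq1$. Let $0<\beta\leq1/10$ and $M:=e^{70k/\beta}$. Then there is a map $S^k\ni a\mapsto u_a\in W^{1,2}(X)$ such that $u_{-a}=-u_a$ and
\[
\|u_a\|=1,\quad |u_a|\leq M,\quad \E(u_a)\leq1+7\beta^2,\quad \|u_a-u_b\|\leq\frac8\beta|a-b|.
\]
\end{thm}

We first deduce Theorem \ref{thm:sep}. The idea of bisecting finitely many sets by one test function goes back to Gromov; see \cite{Fu3}.

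\begin{proof}[Proof of Theorem \ref{thm:sep}]
Put $\kappa:=e^{-1500k}$ and $r:=1/10$. By scaling, it suffices to derive a contradiction from $\lambda_k(X)<1$ and $\sep_k(X;\kappa)<r$.

For $0\leq j\leq k$ let $n_j$ be the largest number of Borel sets of measure at least $2^j\kappa$ whose mutual distances are at least $r$. Then $k\geq n_0\geq\dots\geq n_k\geq1$, so $n_j=n_{j+1}=:n$ for some $j<k$. Choose sets $A_1,\dots,A_n$ of measure at least $2^{j+1}\kappa$ with mutual distances at least $r$.

Take $u_a$ from Theorem \ref{thm:key} with $\beta=1/10$, so that $M=e^{700k}$. Put $t:=1/50$ and $\chi(s):=\max\{-1,\min\{1,10s\}\}$. Since $n\leq k$, the Borsuk-Ulam theorem gives $a\in S^k$ such that $f:=P_tu_a$ satisfies
\[
\int_{A_i}\chi(f)\,d\mu=0\qquad(i=1,\dots,n).
\]
Hence each of the sets $X_+:=\{f>-1/10\}$ and $X_-:=\{f<1/10\}$ contains at least half of the measure of every $A_i$. The $n=n_j$ sets $A_i\cap X_+$ have measure at least $2^j\kappa$. By the maximality of $n_j$, the set $\{x\mid d(x,X_+)\geq r\}$ has measure less than $2^j\kappa$. The same holds for $X_-$.

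Thus, outside a set of measure at most $2^k\kappa$, every point $x$ has a point $x'$ with $d(x,x')<r$ and $|f(x)|\leq|f(x)-f(x')|+1/10$. By \eqref{eq:harnack} and $\int P_t(u_a^2)d\mu=1$,
\[
\|f\|\leq\frac1{10}+(e^{1/4}-1)^{1/2}+M(2^k\kappa)^{1/2}<\frac34.
\]
But $\|f-u_a\|^2\leq t\E(u_a)\leq1/25$, so $\|f\|\geq4/5$. This contradiction proves \eqref{eq:main}. The second assertion follows by taking $\kappa=e^{-1500k}$ in \eqref{eq:logsep}.
\end{proof}

Let us describe the plan for Theorem \ref{thm:key}. If every function with very small support has Rayleigh quotient somewhat larger than $1$, we can cut off the large values of the eigenfunctions. Otherwise there is a function $u_0$ with very small support and quotient about $1$. The model for this situation is the measure $e^{-2s}ds$ on a long interval, where translates of one test function have the same quotient at every scale of volume. In general nothing can be translated. Instead we spread the density $u_0^2$ by optimal transport until it has a prescribed profile, and use the Kantorovich potential as the coordinate $s$.

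The next lemma says that this spreading does not increase the total variation. It is a relative, for the $L^1$-Wasserstein distance, of the BV estimates for Wasserstein projections in \cite{DMSV,DMR}. Comparing an optimizer with its heat flow is a known device; see for instance \cite{MMS}.

\begin{lem}\label{lem:pot}
Let $X$ be an $\rcd(0,\infty)$ space. Let $\sigma:[s_0,s_1]\to\R$ be nondecreasing, continuous and piecewise $C^1$, and let $\rho\in W^{1,2}(X)$ satisfy $\sigma(s_0)\leq\rho\leq\sigma(s_1)$. Then there is a $1$-Lipschitz function $\varphi:X\to[s_0,s_1]$ such that
\[
\int\sigma(\varphi)\,d\mu=\int\rho\,d\mu,\qquad
\int_{\{\sigma(\varphi)\neq\rho\}}\sigma'(\varphi)\,d\mu\leq\int|\nabla\rho|\,d\mu .
\]
\end{lem}

\begin{proof}
Extend $\sigma$ continuously to $\R$ by constants and let $U$ be a primitive of $\sigma$. On the convex set of bounded $1$-Lipschitz functions consider
\[
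J(\varphi):=\int\big(\rho\varphi-U(\varphi)\big)\,d\mu .
\]
Truncating $\varphi$ to $[s_0,s_1]$ does not decrease $J$. A sequence of $1$-Lipschitz functions with values in $[s_0,s_1]$ has a pointwise convergent subsequence, because $X$ is separable. So $J$ has a maximizer $\varphi$ with values in $[s_0,s_1]$. Put $\xi:=\rho-\sigma(\varphi)$, a bounded element of $W^{1,2}(X)$. Differentiating $J$ along segments gives
\begin{equation}\label{eq:vi}
\int(\psi-\varphi)\xi\,d\mu\leq0\qquad\text{for all bounded $1$-Lipschitz }\psi .
\end{equation}
The choices $\psi=\varphi\pm1$ give the first assertion. By (R1) and (R2) we may also choose $\psi=P_t\varphi$. Since
\begin{equation}\label{eq:lim}
\lim_{t\to0}\frac1t\int(P_t\varphi-\varphi)\xi\,d\mu=-\E(\varphi,\xi),
\end{equation}
we obtain $\E(\varphi,\xi)\geq0$.

\begin{claim}\label{cl:eik}
We have $|\nabla\varphi|=1$ a.e.\ on $\{\xi\neq0\}$.
\end{claim}
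\begin{proof}
Put $G_t:=P_t(1-|\nabla\varphi|)$, which takes values in $[0,1]$, and
\[
\eta_t:=\frac{\sqrt t}{3}\,G_t^2\,P_t(\sgn\xi).
\]
By (R2), $|\nabla P_t\varphi|\leq1-G_t$. By (R3), $|\nabla\eta_t|\leq(2G_t+G_t^2)/3\leq G_t$. Hence $\psi=P_t\varphi+\eta_t$ is $1$-Lipschitz by (R1). Insert it in \eqref{eq:vi}, divide by $\sqrt t$ and let $t\to0$. By \eqref{eq:lim} and the strong continuity of $P_t$ we get
$\int(1-|\nabla\varphi|)^2|\xi|\,d\mu\leq0$.
\end{proof}

By the claim and locality, each level set of $\varphi$ meets $\{\xi\neq0\}$ in a null set, so $\sigma'(\varphi)$ is defined a.e.\ on $\{\xi\neq0\}$. Moreover $\nabla\xi=0$ a.e.\ on $\{\xi=0\}$. Therefore
\[
0\leq\E(\varphi,\xi)=\int_{\{\xi\neq0\}}\big(\langle\nabla\varphi,\nabla\rho\rangle-\sigma'(\varphi)\big)\,d\mu ,
\]
which gives the second assertion.
\end{proof}

We now move a tail to a prescribed scale $\kappa$ of volume. The profile $g$ below comes from the exponential model, as do the test functions of Brooks \cite{Br}.

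\begin{lem}\label{lem:tail}
Let $X$ be an $\rcd(0,\infty)$ space, $0<\beta\leq1$ and $0<\kappa\leq1/4$. Suppose that some $u_0\in W^{1,2}(X)$ satisfies
\[
\E(u_0)<\|u_0\|^2,\qquad \mu(u_0\neq0)\leq v:=\beta^2\kappa/20 .
\]
Then there is a $1$-Lipschitz function $u:X\to[0,1]$ such that
\[
\|u\|^2\geq\kappa/4,\qquad\mu(u>0)\leq5e^{10/\beta}\kappa,\qquad\E(u)\leq(1+2\beta^2)\|u\|^2 .
\]
\end{lem}

\begin{proof}
After truncation we may assume that $u_0$ is bounded. Then $\rho:=\kappa u_0^2/\|u_0\|^2$ belongs to $W^{1,2}(X)$ and satisfies $\int\rho\,d\mu=\kappa$ and $\int|\nabla\rho|\,d\mu\leq2\kappa$.

Put $\gamma:=1+\beta^2$, and define $r\in(0,\pi/\beta)$ by $1+\beta\cot\beta r=\gamma/2$. Let
\[
g(s):=\frac{e^s\sin\beta s}{e^r\sin\beta r}\quad(0\leq s\leq r),\qquad g(s):=1\quad(s\geq r).
\]
On $(0,r)$ we have $g'/g=1+\beta\cot\beta s\geq\gamma/2$, and hence $g''=2g'-\gamma g\geq0$. So $g'$ increases from $g'(0)\geq\beta e^{-\pi/\beta}\geq e^{-5/\beta}$ to $\gamma/2\leq1$. In particular $g$ is $1$-Lipschitz with values in $[0,1]$.

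Define $S:=gg'$ on $[0,r)$ and $S:=\gamma/2$ on $[r,\infty)$. This function is continuous. On $(0,r)$ we have $S'=g'^2+gg''$, so that $g'^2\leq S'\leq3$. For all $s\geq0$,
\begin{equation}\label{eq:picone}
1_{(0,r)}\,g'^2-\gamma g^2=1_{(0,r)}\,S'-2S,\qquad S\leq\tfrac12\,1_{(0,r)}\,g'^2+g^2 .
\end{equation}

Put $H:=\max\{1,\|\rho\|_\infty\}$ and choose $R>r$ with $H\alpha_X(R-r)\leq v$. Let $\sigma$ equal $S$ on $[0,R]$ and be affine on $[R,R+1]$ with $\sigma(R+1)=H$. Take $\varphi:X\to[0,R+1]$ from Lemma \ref{lem:pot}.

Since $\int\sigma(\varphi)d\mu=\kappa$, we have $\mu(\varphi\geq r)\leq2\kappa\leq1/2$. Hence $\mu(\varphi>R)\leq\alpha_X(R-r)$, and therefore
\begin{equation}\label{eq:mass}
\int S(\varphi)\,d\mu\geq\kappa-v .
\end{equation}
Let $W:=\{0<\varphi<r\}$. At a point of $W$ where $\sigma(\varphi)=\rho$ we have $\rho>0$, so these points have measure at most $v$. Lemma \ref{lem:pot} thus gives
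\begin{equation}\label{eq:flux}
\int_WS'(\varphi)\,d\mu\leq2\kappa+3v .
\end{equation}

Put $u:=g(\varphi)$ and $I:=\int_Wg'(\varphi)^2d\mu$. Then $\E(u)\leq I$ by locality. The identity in \eqref{eq:picone}, together with \eqref{eq:mass} and \eqref{eq:flux}, yields
\[
I\leq\gamma\|u\|^2+5v .
\]
The inequality in \eqref{eq:picone} then gives $\kappa-v\leq I/2+\|u\|^2\leq2\|u\|^2+5v/2$. Hence $\|u\|^2\geq\kappa/4$. Consequently $5v\leq\beta^2\|u\|^2$ and $\E(u)\leq(1+2\beta^2)\|u\|^2$.

Finally $e^{-10/\beta}\mu(W)\leq I\leq3\kappa$ by \eqref{eq:flux}, and $\mu(u>0)=\mu(W)+\mu(\varphi\geq r)\leq5e^{10/\beta}\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:key}]
Put $v:=e^{-40(k+2)/\beta}$. We distinguish two cases.

\smallskip
\emph{Case 1: some $u_0$ with $\mu(u_0\neq0)\leq v$ satisfies $\E(u_0)<(1+\beta^2)\|u_0\|^2$.}
For $0\leq j\leq k$ put $\kappa_j:=e^{-40(j+1)/\beta}$, so that $v\leq\beta^2\kappa_j/20$. Apply Lemma \ref{lem:tail} with $\kappa=\kappa_j$ to the distance $\sqrt{1+\beta^2}\,d$, and normalize the resulting function in $L^2$. We obtain functions $e_j$ with $\|e_j\|=1$ and
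\begin{gather*}
|e_j|\leq2\kappa_j^{-1/2},\qquad|\nabla e_j|\leq3\kappa_j^{-1/2},\qquad\mu(e_j\neq0)\leq5e^{10/\beta}\kappa_j,\\
\E(e_j)\leq(1+\beta^2)(1+2\beta^2)\leq1+4\beta^2 .
\end{gather*}
For $i<j$, the Cauchy-Schwarz inequality on $\{e_j\neq0\}$ shows that both $|\int e_ie_j\,d\mu|$ and $|\E(e_i,e_j)|$ are at most
\[
3\sqrt2\,\big(\mu(e_j\neq0)/\kappa_i\big)^{1/2}\leq10\,e^{-15(j-i)/\beta}.
\]
So in each of the two Gram matrices, the absolute values of the off-diagonal entries of any row sum to at most $\beta^2$. For $a\in\R^{k+1}$ the function $f_a:=\sum_ja_je_j$ therefore satisfies
\[
\big|\|f_a\|^2-|a|^2\big|\leq\beta^2|a|^2,\qquad\E(f_a)\leq(1+5\beta^2)|a|^2 .
\]
For $a\in S^k$ put $u_a:=f_a/\|f_a\|$. Then $\E(u_a)\leq1+7\beta^2$, $|u_a|\leq4\kappa_k^{-1/2}\leq M$ and $\|u_a-u_b\|\leq3|a-b|$.

\smallskip
\emph{Case 2: every $u_0$ with $\mu(u_0\neq0)\leq v$ satisfies $\E(u_0)\geq(1+\beta^2)\|u_0\|^2$.}
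Since $\lambda_k(X)<1$, there is a linear isometry $a\mapsto f_a$ from $\R^{k+1}$ into $L^2(\mu)$ with $\E(f_a)\leq|a|^2$. We use a localization of IMS type in the values of $f_a$. Define
\[
\vartheta(s):=\min\Big\{\frac\pi2,\ \frac\beta2\log_+\big(\sqrt v\,|s|\big)\Big\},\quad
\Theta_1(s):=s\cos\vartheta(s),\quad\Theta_2(s):=s\sin\vartheta(s).
\]
These functions satisfy
\[
\Theta_1^2+\Theta_2^2=s^2,\qquad\Theta_1'^2+\Theta_2'^2=1+s^2\vartheta'^2\leq1+\frac{\beta^2}4,\qquad|\Theta_1|\leq\frac{e^{\pi/\beta}}{\sqrt v}.
\]
For $a\in S^k$ put $w_i:=\Theta_i(f_a)$. By Chebyshev's inequality $\mu(w_2\neq0)\leq v$. The hypothesis of this case gives
\[
0\leq\E(w_1)\leq1+\frac{\beta^2}4-(1+\beta^2)(1-\|w_1\|^2)=(1+\beta^2)\|w_1\|^2-\frac{3\beta^2}4 .
\]
Hence $\|w_1\|\geq\beta/2$, and $u_a:=w_1/\|w_1\|$ satisfies $\E(u_a)\leq1+\beta^2$ and
$|u_a|\leq2e^{\pi/\beta}/(\beta\sqrt v)\leq M$. Since $\Theta_1$ is odd and $2$-Lipschitz, we have $u_{-a}=-u_a$ and $\|u_a-u_b\|\leq8|a-b|/\beta$.
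\end{proof}

\section{Proofs of Theorems \ref{thm:theta} and \ref{thm:sharp}}

Given a coupling $\pi$ of $\mu$ and $\nu$, we regard $L^2(\mu)$ and $L^2(\nu)$ as subspaces of $L^2(\pi)$.

\subsection{Exponentials of Lipschitz functions}

\begin{proof}[Proof of Theorem \ref{thm:theta}]
If $\varphi$ is bounded and $h$-Lipschitz, then $\E(e^\varphi)\leq h^2\|e^\varphi\|^2$. So the lower bound follows from \eqref{eq:spec}.

For the upper bound, suppose that \eqref{eq:theta} holds for some $h>0$ and some $E$ with $\dim E\leq k$. We first show that every nonnegative $f\in W^{1,2}(X)$ satisfies
\begin{equation}\label{eq:approx}
\dist(f,E)\leq\frac12\|f\|+\Big(\frac2h\|f\|\sqrt{\E(f)}\Big)^{1/2}.
\end{equation}
By truncation we may assume that $f$ is bounded. For $\eta>0$ apply Lemma \ref{lem:pot} to $\rho=f^2+\eta$ and $\sigma(s)=e^{2hs}$ on a sufficiently long interval, and put $u:=e^{h\varphi}$. Then $\|u\|^2=\int\rho\,d\mu$ and
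\[
\|\sqrt\rho-u\|^2\leq\int|\rho-u^2|\,d\mu\leq2\int_{\{u^2\neq\rho\}}u^2\,d\mu\leq\frac1h\int|\nabla\rho|\,d\mu\leq\frac2h\|f\|\sqrt{\E(f)} .
\]
Applying \eqref{eq:theta} to $u$ and letting $\eta\to0$ proves \eqref{eq:approx}.

Now let $\lambda>\lambda_k(X)$. There is $f$ orthogonal to $E$ with $\|f\|=1$ and $\E(f)\leq\lambda$. Its positive and negative parts satisfy $\|f_+\|^2+\|f_-\|^2=1$ and $\E(f_+)+\E(f_-)\leq\lambda$. By \eqref{eq:approx} and the Cauchy-Schwarz inequality,
\[
1=\dist(f,E)\leq\dist(f_+,E)+\dist(f_-,E)\leq\frac1{\sqrt2}+\frac{2\lambda^{1/4}}{\sqrt h}.
\]
This gives $h\leq50\sqrt\lambda$.
\end{proof}

\begin{rem}
Theorem \ref{thm:theta} compares all eigenvalues at once under coarse maps. Let $X$ be $\rcd(0,\infty)$, let $Y$ be Hilbertian, and let a coupling $\pi$ satisfy $d(x,x')\leq d(y,y')+r$ for all $(x,y),(x',y')\in\supp\pi$. Then
\[
\lambda_k(X)^{-1/2}\leq100\big(\lambda_k(Y)^{-1/2}+r\big)\qquad\text{for every }k\geq1 .
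\]
Indeed, for a bounded $h$-Lipschitz function $\varphi$ on $X$, the $h$-Lipschitz function $\psi(y):=\inf_{(x',y')\in\supp\pi}(\varphi(x')+h\,d(y,y'))$ satisfies $\varphi-hr\leq\psi\leq\varphi$ on $\supp\pi$. For $0<\Lambda<\lambda_k(Y)$ and $E\subseteq L^2(\nu)$ as in \eqref{eq:spec}, we get $\dist(e^\varphi,E)\leq h(r+\Lambda^{-1/2})\|e^\varphi\|$. Projecting $E$ orthogonally into $L^2(\mu)$ shows that $2\theta_k(X)\geq(r+\Lambda^{-1/2})^{-1}$.
\end{rem}

\subsection{Transfer of test functions}
A bounded test function can be encoded, together with its energy, by the distance functions from its sublevel sets. We use a finite version of the Hopf-Lax formula.

\begin{lem}\label{lem:transfer}
Let $X$ be an $\rcd(0,\infty)$ space, $M\geq10$, and let $u\in W^{1,2}(X)$ satisfy $|u|\leq M$ and $\E(u)\leq2$. There are at most $3M^7$ functions $\varphi_j:X\to[0,1]$, each $1$-Lipschitz, with the following property. If $(Y,\nu)$ is a Hilbertian mm-space, $\pi$ is a coupling of $\mu$ and $\nu$, and $\psi_j:Y\to[0,1]$ are $1$-Lipschitz with $\int|\varphi_j-\psi_j|\,d\pi\leq M^{-21}$, then some $w\in W^{1,2}(Y)$ satisfies
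\[
\|u-w\|_{L^2(\pi)}\leq\frac5M,\qquad\E(w)\leq\E(u)+\frac7M .
\]
\end{lem}

\begin{proof}
Put $t:=M^{-2}$, $f:=P_{2t}u$ and $G:=P_t|\nabla P_tu|$. Then $|f|\leq M$, $\|u-f\|\leq2/M$ and $\|G\|^2\leq\E(u)$. By (R2) and (R3), $|\nabla f|\leq G\leq M^2$ and $G$ is $M^3$-Lipschitz.

\begin{claim}\label{cl:taylor}
If $\delta=d(x,x')$, then $|f(x)-f(x')|\leq G(x)\delta+3M^3\delta^2$.
\end{claim}
\begin{proof}
Assume $\delta>0$, and put $K:=G(x)+3M^3\delta$ and $\zeta:=K(3\delta-d(x,\cdot))_+$. We have $G\leq K$ on $\{\zeta>0\}$. By locality, the function
\[
\tilde f:=\max\{-\zeta,\min\{f-f(x),\zeta\}\}
\]
satisfies $|\nabla\tilde f|\leq K$ a.e. It is continuous, so it is $K$-Lipschitz by (R1). Thus $|\tilde f(x')|\leq K\delta<\zeta(x')$, which forces $\tilde f(x')=f(x')-f(x)$.
\end{proof}

Consider the numbers $t_j:=jM^{-6}$, $j\in\mathbb Z$, for which $t_j\leq M+M^{-6}$ and $\{f\leq t_j\}\neq\emptyset$. There are at most $3M^7$ of them. Define
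\[
\varphi_j(x):=\min\{1,\,d(x,\{f\leq t_j\})\}.
\]
We have $t_j\geq f-G\varphi_j-3M^3\varphi_j^2$. This follows from Claim \ref{cl:taylor} where $\varphi_j<1$, and from $t_j\geq-M$ where $\varphi_j=1$.

For $\tau\in[M^{-6},M^{-5}]$ put
\[
q_\tau:=\min_j\Big(t_j+\frac{\varphi_j^2}{2\tau}\Big)\ \text{ on }X,\qquad
w_\tau:=\min_j\Big(t_j+\frac{\psi_j^2}{2\tau}\Big)\ \text{ on }Y .
\]
Completing the square in the preceding lower bound for $t_j$, and choosing for the upper bound the least $t_j\geq f(x)$, we find
\begin{equation}\label{eq:q}
f-\frac{\tau G^2}{2(1-6M^{-2})}\leq q_\tau\leq f+M^{-6}.
\end{equation}
In particular $|q_\tau-f|\leq1/M$. Moreover $|w_\tau-q_\tau|\leq M^6\max_j|\varphi_j-\psi_j|\leq M^6$, whence
\begin{equation}\label{eq:wq}
\|w_\tau-q_\tau\|_{L^1(\pi)}\leq3M^{-8},\qquad\|w_\tau-q_\tau\|_{L^2(\pi)}\leq2/M .
\end{equation}
So $\|u-w_\tau\|_{L^2(\pi)}\leq5/M$ for every $\tau$.

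Let $p_\tau(y)$ be the largest value of $\psi_j(y)/\tau$ among the indices $j$ attaining the minimum in $w_\tau(y)$. By locality, $|\nabla w_\tau|\leq p_\tau$ a.e. For fixed $y$, the number $w_\tau(y)$ is a minimum of finitely many affine functions of $1/\tau$. Thus $\partial_\tau w_\tau(y)=-p_\tau(y)^2/2$ for all but finitely many $\tau$. Fubini's theorem, \eqref{eq:q} and \eqref{eq:wq} give
\begin{align*}
\frac12\int_{M^{-6}}^{M^{-5}}\!\!\int p_\tau^2\,d\nu\,d\tau
&=\int(w_{M^{-6}}-w_{M^{-5}})\,d\nu\\
&\leq M^{-6}+\frac{M^{-5}\E(u)}{2(1-6M^{-2})}+6M^{-8}.
\end{align*}
Since $M\geq10$ and $\E(u)\leq2$, some $\tau$ satisfies $\int p_\tau^2\,d\nu\leq\E(u)+7/M$. We take $w:=w_\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
After multiplying both distances by $\sqrt\lambda$ we may assume that $\lambda=1$. Put $\beta:=1470k/L$, which is at most $1/10$ if $c\geq14700$. Take $u_a$ and $M=e^{70k/\beta}$ from Theorem \ref{thm:key}, and note that $M^{21}=e^L$.

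Choose a $\beta^3$-net of $S^k$ with at most $(3/\beta^3)^{k+1}\leq M$ points. Apply Lemma \ref{lem:transfer} to $u_b$ for each point $b$ of the net. Let $\varphi_i$ be all the functions so obtained. Their number is at most $3M^8\leq e^L$.

Let $Y$, $\pi$ and $\psi_i$ be as in the statement. Let $0<\Lambda<\lambda_k(Y)$ and take $E\subseteq L^2(\nu)$ as in \eqref{eq:spec}. By the Borsuk-Ulam theorem, some $u_a$ is orthogonal to $E$ in $L^2(\pi)$. Choose $b$ in the net with $|a-b|\leq\beta^3$, and let $w$ be given by Lemma \ref{lem:transfer} for $u_b$. Then
\[
\|u_a-w\|\leq8\beta^2+\frac5M\leq9\beta^2,\qquad\E(w)\leq1+7\beta^2+\frac7M\leq1+8\beta^2 .
\]
Hence $\dist(w,E)\geq1-9\beta^2$, and \eqref{eq:spec} gives
\[
\Lambda\leq\frac{1+8\beta^2}{(1-9\beta^2)^2}\leq1+40\beta^2 .
\]
This proves \eqref{eq:sharp}.
\end{proof}

\subsection{Consequences}

\begin{proof}[Proof of Corollary \ref{cor}]
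In each part, $\varphi_i$ are the functions of Theorem \ref{thm:sharp}.

(1) Put $\eta:=e^{-2L}$. Partition $X$ into at most $(1+1/\eta)^{e^L}$ nonempty Borel sets $A_j$ on which every $\varphi_i$ oscillates by at most $\eta$. Pick $x_j\in A_j$ and define
\[
\psi_i(y):=\min\Big\{1,\ \min_{l:\,B_l\neq\emptyset}\big(\varphi_i(x_l)+\sqrt\lambda\,d(y,B_l)\big)\Big\}.
\]
Since $\varphi_i(x_j)-\varphi_i(x_l)\leq\sqrt\lambda\,d(A_j,A_l)+2\eta$, we have $\varphi_i(x_j)-3\eta\leq\psi_i\leq\varphi_i(x_j)$ on $B_j$. There is a coupling $\pi$ giving mass at least $\sum_j\min\{\mu(A_j),\nu(B_j)\}\geq1-\eta$ to $\bigcup_jA_j\times B_j$. Thus $\int|\varphi_i-\psi_i|\,d\pi\leq5\eta\leq e^{-L}$, and Theorem \ref{thm:sharp} applies.

(2) We may assume that $\lambda_k(X)<1/\e$. Let $\lambda_k(X)<\lambda\leq1/\e$ and $L:=\frac14\log(1/\e)$. Apply the definition of $\dconc$ to $\varphi_i/\sqrt\lambda$, multiply the resulting function by $\sqrt\lambda$, and truncate it to $[0,1]$. This gives $\psi_i$ with
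\[
\int|\varphi_i-\psi_i|\,d\pi\leq\e\sqrt\lambda+\e\leq2\sqrt\e\leq e^{-L}.
\]
Use Theorem \ref{thm:sharp} and let $\lambda\downarrow\lambda_k(X)$. If both spaces are $\rcd(0,\infty)$, their roles can be exchanged, and continuity follows.

(3) Suppose that $\liminf_n\lambda_k(X_n)<\lambda<\infty$. Fix $L\geq ck$, integers $N\geq e^L$ and $R\geq\lambda^{-1/2}$, and $\e>0$ with $\e\sqrt\lambda+\e\leq e^{-L}$. Choose $n$ such that $\lambda_k(X_n)<\lambda$ and such that $\mathcal M(X_n;N,R)$ and $\mathcal M(X_m;N,R)$ have Hausdorff distance less than $\e$ for all $m\geq n$. Let $\Phi:X_n\to[-R,R]^N$ have the coordinates $\varphi_i/\sqrt\lambda$, completed by zeros.

For $m\geq n$ there is a $1$-Lipschitz map $\Psi:X_m\to[-R,R]^N$ whose law is at Prohorov distance less than $\e$ from that of $\Phi$. By Strassen's theorem and disintegration, some coupling $\pi$ of the measures of $X_n$ and $X_m$ satisfies $\pi(\|\Phi-\Psi\|_\infty>\e)\leq\e$. As in (2), Theorem \ref{thm:sharp} gives $\lambda_k(X_m)\leq(1+ck^2/L^2)\lambda$. Since $L$ and $\lambda$ are arbitrary, $\limsup_m\lambda_k(X_m)\leq\liminf_n\lambda_k(X_n)$. The last assertion follows by interlacing two sequences with the same limit pyramid.

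(4) Extend $\varphi_i$ from $\supp\mu$ to a $\sqrt\lambda$-Lipschitz function $\psi_i:\R^n\to[0,1]$. Take a coupling with $\pi(x\neq y)\leq\e$, apply Theorem \ref{thm:sharp} with $L=\log(1/\e)$, and let $\lambda\downarrow\lambda_k(\mu)$.
\end{proof}

\section{Examples and conjecture}\label{sec:ex}

\begin{ex}[Optimality]\label{ex:exp}
Let $X_R$ be the interval $[0,R]$ with the probability measure $\mu_R$ proportional to $e^{-x}dx$. This is a compact weighted Alexandrov space satisfying $\cd(0,\infty)$. The derivative of a Neumann eigenfunction solves $g''-g'+\lambda g=0$ with $g(0)=g(R)=0$. Hence
\[
\lambda_k(X_R)=\frac14+\frac{\pi^2k^2}{R^2}\qquad(k\geq1).
\]
Since $\mu_R((s,R])<e^{-s}$ for $s>0$, every set of measure at least $\kappa\in(0,1)$ meets $[0,\log(1/\kappa)]$. Therefore
\[
\sep_k(X_R;\kappa)\leq\frac1k\log\frac1\kappa,\qquad\text{while}\qquad\lambda_k(X_R)\leq1\ \text{ for }R\geq4k .
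\]
So \eqref{eq:logsep} cannot imply more than $\sqrt{\lambda_k}\geq D/k$. Also, \eqref{eq:main} fails for large $k$ if the volume is replaced by $e^{-o(k)}$, whatever constant is put in place of $10$.

Next, $\mu_R$ and $\mu_{2R}$ differ by at most $e^{-R}$ on every set, so $\dconc(X_R,X_{2R})\leq e^{-R}$. For $R\geq k$ we have
\[
\frac{\lambda_k(X_R)}{\lambda_k(X_{2R})}=\frac{1+4\pi^2k^2/R^2}{1+\pi^2k^2/R^2}\geq1+\frac{k^2}{R^2}.
\]
Thus the errors in Theorem \ref{thm:sharp} and in Corollary \ref{cor} (2) and (4) are optimal up to the value of $c$. In particular $\lambda_k$ is not H\"older continuous in $\dconc$ on the class of $\rcd(0,\infty)$ spaces.
\end{ex}

\begin{ex}[Negative curvature]
Let $Z_n$ be $(-\infty,3n]$ with the probability measure proportional to $e^{-V_n}dx$, where
\[
V_n(x):=\begin{cases}x^2/2,&x\leq n,\\ n^2-(2n-x)^2/2,&n\leq x\leq2n,\\ n^2,&2n\leq x\leq3n.\end{cases}
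\]
Then $V_n''\geq-1$, so $Z_n$ is an $\rcd(-1,\infty)$ space. Test functions supported in $[2n,3n]$ show that $\lambda_k(Z_n)\to0$ for every $k$.

On the other hand $V_n\geq x^2/9$, and the measures converge in total variation to the standard Gaussian measure, for which $\lambda_k=k$. Hence $\sep_k(Z_n;\kappa)$ stays bounded for each $\kappa>0$. Also $\theta_k(Z_n)$ stays bounded away from zero, because $|e^{\varphi-\varphi(0)}-1|\leq e^{h|x|}-1$ for $h$-Lipschitz $\varphi$. So all three theorems fail under the curvature bound $-1$, and by scaling under any negative bound.
\end{ex}

Our proofs use the linearity of the heat flow. For $k=1$, the passage from exponential concentration to a Poincar\'e inequality in \cite{GRS} uses only optimal transport. This suggests that the Hilbertian assumption is not essential.

\begin{conj}
Theorem \ref{thm:sep} holds, with other universal constants, for every mm-space satisfying $\cd(0,\infty)$. Here $\lambda_k$ is defined as the infimum of $\sup_a\E(u_a)$ over all odd continuous maps $a\mapsto u_a$ from $S^k$ to the unit sphere of $L^2(\mu)$.
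\end{conj}

\end{document}
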